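\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{definition}
\newtheorem{defi}{Definition}[subsection]
\newtheorem{thm}[defi]{Theorem}
\newtheorem{prop}[defi]{Proposition}
\newtheorem{lem}[defi]{Lemma}
\newtheorem{rem}[defi]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\LH}{\mathbb{H}}
\newcommand{\LC}{\mathcal{L}}
\newcommand{\eps}{\epsilon}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\tot}{\operatorname{Tot}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Mfld}{\mathrm{Mfld}}

\title{On Cohen-Jones Isomorphism\\ and Commutativity of Cochains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By the Cohen-Jones isomorphism, the loop product of a simply connected closed manifold $M$ depends only on the associative algebra of cochains $C^*(M)$. We determine how much commutativity of $C^*(M)$ is needed for the Batalin-Vilkovisky structure. This structure is an invariant of the $E_1$-algebra in characteristic zero, of the $E_2$-algebra in odd characteristic, and of the $E_3$-algebra in characteristic two. These numbers cannot be lowered. In particular, for every prime $p$ there are manifolds with equivalent integral cochain algebras and different mod $p$ string topology. At the chain level, no finite amount of commutativity suffices in positive characteristic, and we find the rate at which the required amount grows. We also prove a converse of the Cohen-Jones isomorphism: the ring spectrum $LM^{-TM}$ determines the cochain algebra, and hence the rational homotopy type of $M$.
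\end{abstract}

\begin{center}
2020MSC\ primary: 55P50,\ secondary: 55P48, 16E40\\
Keywords: BV-algebra, Hochschild cohomology, little cubes operad,\\ Steenrod operation
\end{center}

\tableofcontents

\section{Introduction}

In what follows, $M$ and $N$ stand for closed, oriented, simply connected smooth manifolds. We write $d$ for the dimension of $M$ and $LM$ for the space of continuous maps $S^1\to M$.

Chas and Sullivan \cite{cs} found that $\LH_*(M;k)=H_{*+d}(LM;k)$ is a BV-algebra. Its product is the loop product, its unit is the class $[M]$ of constant loops, and its operator $\Delta$ comes from rotation of loops. Cohen and Jones \cite{cj} proposed to describe string topology in terms of the cochain algebra, through an isomorphism
\[
\LH_*(M;k)\cong HH^{-*}(C^*(M;k)).
\]
For the product, this program has been carried out at the level of spectra. Klein \cite{klein} and Moriya \cite{moriya} identified the Cohen-Jones ring spectrum $LM^{-TM}$ with a topological Hochschild cohomology.

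For the operator $\Delta$, the situation depends on $k$. In characteristic zero, F\'elix and Thomas \cite{ft} computed $\Delta$ from a commutative model of $M$. Menichi \cite{menichi} showed that the same recipe, applied to the Frobenius algebra $H^*(S^2;\F_2)$, gives the wrong BV-algebra. Poirier and Tradler \cite{pt} corrected this example by using a homotopy inner product. For compact Lie groups, see \cite{mukilraj}.

These results leave a basic question. \emph{Is string topology a function of the associative algebra $C^*(M;k)$ at all? If not, what else is needed?} Menichi's example does not decide this, as it compares a manifold with an abstract algebra and not with another manifold. We know of no earlier answer in any positive characteristic.

The cochain algebra is an $E_\infty$-algebra, so it is an $E_r$-algebra for each $r\geq 1$, and the number $r$ measures how much commutativity is remembered. We call a structure an \emph{$E_r$-invariant over $k$} if it is isomorphic for $M$ and $N$ whenever $C^*(M;k)$ and $C^*(N;k)$ are equivalent $E_r$-algebras. Our main theorem answers the question for all fields.

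\begin{thm}\label{main1}
Let $k$ be a field and $r\geq 1$. The BV-algebra $\LH_*(M;k)$ is an $E_r$-invariant over $k$ if and only if
\[
r\geq
\begin{cases}
1 & \text{when } \operatorname{char}k=0,\\
2 & \text{when } \operatorname{char}k \text{ is odd},\\
3 & \text{when } \operatorname{char}k=2.
\end{cases}
\]
The following examples show that the bounds are sharp.
\begin{itemize}
\item[(1)] For each prime $p$, there is an $S^3$-bundle over $\CP^{p-1}$ whose integral cochain algebra is $E_1$-equivalent to that of $\CP^{p-1}\times S^3$, but whose BV-algebra in characteristic $p$ is different.
\item[(2)] The two linear $S^4$-bundles over $S^2$ have $E_2$-equivalent integral cochain algebras, but different BV-algebras in characteristic two.
\end{itemize}
\end{thm}

In these examples the two manifolds have isomorphic Gerstenhaber algebras, and the chain complexes of their loop spaces are equivalent as complexes with a circle action. No isomorphism respects both structures at once.

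We next consider the chain level. Put $\LC(M)=C_*(LM;k)[-d]$. Constant loops are fixed by rotation, so the unit is an equivariant map $\tau(M):k\to\LC(M)$. In algebraic terms, $\tau(M)$ is the Calabi-Yau structure of $C^*(M;k)$. One may think of it as a power series in the generator $u\in H^2(BS^1)$. For $0\leq j\leq\infty$, a \emph{$j$-equivalence} is an equivariant equivalence $\LC(N)\to\LC(M)$ which preserves the loop product on homology and preserves $\tau$ modulo $u^{j+1}$ (see Definition \ref{Djeq}).

A $0$-equivalence induces an isomorphism of BV-algebras. At the other end, a refinement of string topology to an algebra over the framed little discs operad, or to a field theory such as that of \cite{bianchi}, contains the rotation and the unit among its operations. So an equivalence of such refinements is an $\infty$-equivalence.

Let $r_j(k)\in\{1,2,\dots,\infty\}$ be the least $r$ such that any two manifolds with $E_r$-equivalent cochain algebras over $k$ are $j$-equivalent.

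\begin{thm}\label{main2}
Let $k$ be a field or $\Z$, and let $0\leq j<\infty$.
\begin{itemize}
\item[(1)] If $k$ is a field of characteristic zero, then $r_j(k)=r_\infty(k)=1$.
\item[(2)] If $k$ has characteristic two or $k=\Z$, then $r_j(k)=2j+3$.
\item[(3)] If $k$ has odd characteristic $p$, then $r_0(k)=2$ and
\[
\Big\lfloor\frac{2j}{p-1}\Big\rfloor+2\ \leq\ r_j(k)\ \leq\ \Big\lceil\frac{2j}{p-1}\Big\rceil+3 .
\]
\end{itemize}
In particular, over $\Z$ and in every positive characteristic, chain-level string topology is not an $E_r$-invariant for any finite $r$.
\end{thm}

For odd $p$ and $j\geq 1$ we do not determine the exact value of $r_j(k)$. The two bounds differ by at most two.

Our last theorem says that the loop product, with its higher associativity, carries exactly the same information as the associative cochain algebra. When $k$ is the sphere spectrum $\Sph$, we let $C^*(M;\Sph)$ mean the function spectrum $F(M)$ of maps $M_+\to\Sph$.

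\begin{thm}\label{main3}
Let $k$ be a principal ideal domain or $\Sph$. The $E_1$-algebras $LM^{-TM}\wedge k$ and $LN^{-TN}\wedge k$ over $k$ are equivalent if and only if the $E_1$-algebras $C^*(M;k)$ and $C^*(N;k)$ are equivalent. For $k=\Q$, this holds if and only if $M$ and $N$ have the same rational homotopy type.
\end{thm}

Thus the $A_\infty$-structure of the loop product is a complete rational invariant, while in characteristic $p$ it does not determine even the BV-algebra.

We shall explain the proofs and the origin of their ingredients. We begin with an explicit form of the Cohen-Jones isomorphism (Proposition \ref{Pcj}). It shows that commutativity enters only through one map $\eps:HH(A)\to A$, where $A=C^*(M)$ and $HH$ is the Hochschild chain complex. We do not claim that this proposition is new. Menichi \cite{menichi2} formulated it as an expectation, Malm \cite{malm} gave a version for $C_*(\Omega M)$, and our proof uses the description of the loop product in \cite{ft2}.

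The main task is to find out when $\eps$ is preserved by an $E_r$-equivalence. It is folklore that a framed knot in $\R^3$ defines $\eps$ for $E_3$-algebras, and we use families of knots for the equivariant version. At odd primes we improve the result by the symmetries of the little cubes operad found by Boavida de Brito and Horel \cite{bh1,bh2}. For $r=2$ no knot has the right framing. Here we show that the \emph{square} of the Poincar\'e duality map is preserved. This argument is modelled on Drinfeld's formula for the fourth power of the antipode \cite{drinfeld}.

The other task is to distinguish manifolds. Our examples are sphere bundles, whose cochain algebras we compare by a principle of Heuts and Land \cite{hl}. We separate them by the equivariant homology classes of constant loops. The simplest of these invariants is whether the unit lies in the image of $\Delta$. This is the condition used in \cite{menichi} and called the existence of a dilation in \cite{ss}. To compute the classes we use the Steenrod construction on a free loop space, as B\"okstedt and Ottosen \cite{bo} do.

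The paper is organized as follows. Section \ref{Sprelim} collects known facts and defines $j$-equivalences. Section \ref{Scj} treats the Cohen-Jones isomorphism and proves Theorem \ref{main3}. Section \ref{Sinv} gives the upper bounds. Section \ref{Snoninv} gives the examples, and its last subsection completes the proofs of Theorems \ref{main1} and \ref{main2}.

\subsection{Notation and terminology}

\begin{itemize}
\item $k$ is a principal ideal domain unless we also allow $k=\Sph$. A ring is identified with its Eilenberg-MacLane spectrum. Coefficients in $k$ are usually omitted.
\item $\Mod_k$ is the symmetric monoidal $\infty$-category of $k$-modules \cite{lurie}. Tensor products, $\Hom$ and limits are derived. The grading is homological, and $k[-d]$ lies in degree $-d$.
\item $E_r$ is the little $r$-cubes operad. Algebras are taken in $\Mod_k$ and are unital unless stated otherwise. \emph{Commutative} means $E_\infty$. Over a ring, an $E_1$-equivalence amounts to a zig-zag of quasi-isomorphisms of differential graded algebras.
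\item $\T$ is the circle group. A module with a $\T$-action is a functor $B\T=\CP^\infty\to\Mod_k$, that is, a local system on $\CP^\infty$. Equivariant homology and cohomology are those of the Borel construction. $C_i\subset\T$ is the subgroup of order $i$.
\item For $p=2$, the symbol $P^1$ means $Sq^2$.
\end{itemize}

\section{Preliminary}\label{Sprelim}

\subsection{Factorization homology and Hochschild complexes}

Let $\Mfld_r$ be the $\infty$-category of framed $r$-manifolds, with disjoint union as monoidal product. A morphism is an open embedding together with a homotopy between the given framing and the pulled back one. We use the following facts (see \cite{af} and \cite[\S5.5]{lurie}).

\begin{itemize}
\item[(F1)] An $E_r$-algebra $A$ determines a symmetric monoidal functor $U\mapsto\int_UA$ from $\Mfld_r$ to $\Mod_k$, naturally in $A$. Its value is the colimit of $A^{\otimes\pi_0V}$ over finite disjoint unions of discs $V\to U$.
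\item[(F2)] For an $E_1$-algebra $A$, put $HH(A)=\int_{S^1}A$, with the $\T$-action by rotation. It is naturally equivalent to $A\otimes_{A^e}A$, where $A^e=A\otimes A^{op}$. For an $E_r$-algebra, there is a natural equivariant equivalence $\int_{S^1\times\R^{r-1}}A\simeq HH(A)$.
\item[(F3)] If $A$ is commutative, the symmetric monoidal functor in (F1) factors through the $\infty$-category of spaces, compatibly with (F2). It sends $U$ to the tensor $U\otimes A$ in commutative algebras.
\end{itemize}

For commutative $A$, the map $S^1\to *$ therefore induces an equivariant map
\[
\eps:HH(A)\longrightarrow A,
\]
where $\T$ acts trivially on $A$.

For an $E_1$-algebra $A$, put $Z(A)=\End_{A^e}(A)$ and $HH^*(A)=\pi_{-*}Z(A)$. As $A$ is the unit for the tensor product of bimodules, the composite $yz$ of two classes equals $y\otimes_Az$. This is the cup product. A class $z$ acts on $HH(A)=A\otimes_{A^e}A$ by $\iota_z=1\otimes z$.

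\subsection{Free loop spaces}\label{SSloop}

By the Eilenberg-Moore theorem, $C^*(-)$ sends a homotopy pullback of spaces of finite type over a simply connected base to a pushout of commutative algebras. Put $A=C^*(M)$. It follows that the natural equivariant map
\[
HH(A)=S^1\otimes A\longrightarrow C^*(LM)
\]
is an equivalence. This is Jones' isomorphism \cite{jones,ungheretti}. It takes $\eps$ to the restriction to constant loops, and Connes' operator to the dual of $\Delta$. As $LM$ has finite type, we obtain an equivariant equivalence
\begin{equation}\label{Edual}
\LC(M)\simeq\Hom(HH(A),k[-d]).
\end{equation}
Let $\omega_M:A\to k[-d]$ be the evaluation on the fundamental class. Under (\ref{Edual}), the unit $\tau(M)$ is the equivariant map $\omega_M\circ\eps$.

We also need the splitting of Carlsson and Cohen \cite{cc}. For a connected pointed finite complex $Y$,
\begin{equation}\label{Ecc}
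H^*_{\T}(L\Sigma Y,*\,;\F_p)\cong\bigoplus_{i\geq1}H^*_{C_i}(Y^{\wedge i},*\,;\F_p).
\end{equation}
This is an isomorphism of $\F_p[u]$-modules, where $u$ acts on the $i$-th summand through its restriction to $BC_i$. Indeed, it comes from the Borel equivariant stable splitting $L\Sigma Y\simeq\bigvee_i\T_+\wedge_{C_i}Y^{\wedge i}$ by word length.

\subsection{$j$-equivalences}

\begin{defi}\label{Djeq}
Let $0\leq j\leq\infty$. We denote by $\tau_j(M)$ the homotopy class of the restriction of $\tau(M):k\to\LC(M)$ to a map of local systems on $\CP^j$. A \emph{$j$-equivalence} is an equivariant equivalence $\Phi:\LC(N)\to\LC(M)$ which preserves the loop product on homology and satisfies $\Phi\tau_j(N)=\tau_j(M)$.
\end{defi}

Note that $\tau_0(M)=[M]$, and that a $j$-equivalence is an $i$-equivalence for $i\leq j$.

\begin{defi}
For finite $j$, let $\kappa_j(M)\in H^{\T}_{d+2j}(LM)$ be the image of $[M]\times[\CP^j]$ under the inclusion of constant loops $M\times B\T\to LM_{h\T}$.
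\end{defi}

\begin{lem}\label{Lkappa}
\begin{itemize}
\item[(1)] A $0$-equivalence induces an isomorphism of BV-algebras.
\item[(2)] A $j$-equivalence sends $\kappa_j(N)$ to $\kappa_j(M)$, with coefficients in any commutative $k$-algebra.
\item[(3)] If $[M]$ lies in the image of $\Delta$, then $\kappa_0(M)=0$.
\end{itemize}
\end{lem}

\begin{proof}
An equivariant map commutes with $\Delta$, which gives (1). On colimits, $\tau_j(M)$ induces a map $C_*(\CP^j)\to\LC(M)_{h\T}$ which sends $[\CP^j]$ to $\kappa_j(M)$. This gives (2). Part (3) holds because the map $H_*(LM)\to H_*^{\T}(LM)$ vanishes on the image of $\Delta$.
\end{proof}

\section{Cohen-Jones isomorphism and its converse}\label{Scj}

\subsection{Explicit form of the isomorphism}

\begin{prop}\label{Pcj}
Put $A=C^*(M)$. Under (\ref{Edual}), the formula
\[
D_M(z)=\tau_0(M)\circ\iota_z
\]
defines an isomorphism of algebras $D_M:HH^{-*}(A)\to\LH_*(M)$.
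\end{prop}

\begin{proof}
Put $H=HH(A)=C^*(LM)$. We identify the bimodule $A$ with the cochains on the path space $M^I$, so that $H=A\otimes_{A\otimes A}C^*(M^I)$. Then $H$ is an $A$-module through the evaluation $LM\to M$. For $z\in HH^*(A)$, put $\hat z=\eps\iota_z$. The assignment $z\mapsto\hat z$ is the adjunction equivalence
\[
\Hom_{A\otimes A}(A,A)\simeq\Hom_A(H,A).
\]
By Poincar\'e duality, $\omega_M$ induces an equivalence of $A$-modules $A\simeq\Hom(A,k[-d])$. So composition with $\omega_M$ is an equivalence $\Hom_A(H,A)\simeq\Hom(H,k[-d])$. As $D_M(z)=\omega_M\hat z$, the map $D_M$ is bijective.

We shall describe the cup product. The equivalence of bimodules $A\to A\otimes_AA$ is induced by the concatenation $M^I\times_MM^I\to M^I$. Hence $yz$ is the composite
\[
C^*(M^I)\longrightarrow C^*(M^I)\otimes_AC^*(M^I)\xrightarrow{\ y\otimes_Az\ }A .
\]
The second map is linear over $C^*(M^3)$, which acts on $A$ through the diagonal. So it factors through the base change along the diagonal $M\to M^3$. This base change is $H\otimes_AH=C^*(LM\times_MLM)$, and the resulting map is $\hat y\otimes_A\hat z$. Therefore
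\begin{equation}\label{Ecup}
\widehat{yz}=(\hat y\otimes_A\hat z)\circ\gamma^*,
\end{equation}
where $\gamma:LM\times_MLM\to LM$ is the concatenation of loops.

We turn to the loop product. The Thom isomorphism for the diagonal defines an $A\otimes A$-linear map
\[
\delta:A[-d]\simeq C^*(M^2,M^2-M)\longrightarrow A\otimes A,
\]
and $(\omega_M\otimes\omega_M)\delta=\pm\omega_M$. The Eilenberg-Moore equivalence is natural for pairs of spaces over $M^2$. So the base change
\[
\tilde\delta:(H\otimes_AH)[-d]\longrightarrow H\otimes H
\]
of $\delta$ along $A\otimes A\to H\otimes H$ is the Thom isomorphism for $LM\times_MLM\subset LM\times LM$, followed by the map induced by the collapse. Thus, by definition \cite{cj}, the loop product of $a,b\in\Hom(H,k[-d])$ is $\pm(a\otimes b)\tilde\delta\gamma^*$. As $\hat y\otimes\hat z$ is $A\otimes A$-linear, we have $(\hat y\otimes\hat z)\tilde\delta=\delta(\hat y\otimes_A\hat z)$. By (\ref{Ecup}),
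\[
D_M(y)\cdot D_M(z)=\pm(\omega_M\otimes\omega_M)\,\delta\,(\hat y\otimes_A\hat z)\,\gamma^*=\pm D_M(yz).
\]
With the Koszul convention, the sign does not depend on $y$ and $z$. It is $+1$ because $D_M(1)=[M]$ is the unit.
\end{proof}

By subsection \ref{SSloop}, $D_M$ takes $\Delta$ to the operator obtained by transporting the dual of Connes' operator. This is the BV-structure on $HH^*(A)$ defined in \cite{menichi2}, where its bracket is shown to be the Gerstenhaber bracket. The formula for $D_M$ uses the $E_1$-structure of $A$ and the class $\tau_0(M)$, and nothing else.

\subsection{Proof of Theorem \ref{main3}}

In this subsection we allow $k=\Sph$. By the main theorem of \cite{moriya}, $LM^{-TM}\simeq Z(F(M))$ as non-unital $A_\infty$-ring spectra. A non-unital equivalence between unital algebras can be made unital \cite[\S5.4.3]{lurie}, so we ignore this distinction. Part (1) of the following lemma is the comparison of topological and algebraic Hochschild cohomology which is postponed in \cite{moriya}.

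\begin{lem}\label{Lbase}
Put $A=C^*(M;k)$.
\begin{itemize}
\item[(1)] The base change map $Z(F(M))\wedge k\to Z(A)$ is an equivalence of $E_1$-algebras.
\item[(2)] $\pi_qZ(A)=0$ for $q<-d$. There are maps of $E_1$-algebras $i:A\to Z(A)$ and $e:Z(A)\to A$ which are isomorphisms on $\pi_{-d}$.
\end{itemize}
\end{lem}

\begin{proof}
$Z(A)$ is the totalization of $[q]\mapsto\Hom(A^{\otimes q},A)$. Choose a basepoint of $M$. The cofiber of the unit $k\to A$ is dual to $M\wedge k$, so the fiber of $\tot_q\to\tot_{q-1}$ is $\Sigma^{-q}M^{\wedge q}\wedge A$. Since $M$ is simply connected, this fiber has no homotopy below degree $q-d$.

The map in (1) is an equivalence on each of these fibers, hence on each $\tot_q$. The fiber of $\tot\to\tot_q$ becomes highly connected as $q$ grows, and smashing with $k$ preserves connectivity. This proves (1).

Restriction of scalars along $A\to A\otimes A\to A$ gives algebra maps
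\[
A=\End_A(A)\xrightarrow{\ i\ }\End_{A\otimes A}(A)\xrightarrow{\ e\ }\End_A(A)=A
\]
whose composite is the identity. The map $e$ is the projection to $\tot_0$, so its fiber has no homotopy below degree $1-d$. This proves (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Put $A=C^*(M;k)$ and $A'=C^*(N;k)$. The `if' part follows from Lemma \ref{Lbase} (1).

Conversely, let $h:Z(A)\to Z(A')$ be an equivalence. By Lemma \ref{Lbase} (2), $N$ has dimension $d$, and the algebra map $g=ehi:A\to A'$ is an isomorphism on $\pi_{-d}$. Let $K$ be the quotient of $\pi_0k$ by a maximal ideal. Then $g$ induces a ring homomorphism $H^*(M;K)\to H^*(N;K)$ which is bijective in degree $d$. By Poincar\'e duality, every nonzero ideal of $H^*(M;K)$ contains $H^d(M;K)$, so the homomorphism is injective. Exchanging $M$ and $N$, we see that the two rings have the same dimension, so it is bijective. The cofiber of $g$ is thus a perfect $k$-module which vanishes after base change to every such $K$. It follows that the cofiber is zero.

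For the last assertion, we use the theorem of Campos, Petersen, Robert-Nicoud and Wierstra \cite{cprw}: two commutative differential graded algebras over a field of characteristic zero which are quasi-isomorphic as associative algebras are quasi-isomorphic as commutative algebras. By Sullivan's theory, the commutative algebra $C^*(M;\Q)$ is a complete invariant of the rational homotopy type.
\end{proof}

\section{Invariance under $E_r$-equivalences}\label{Sinv}

\subsection{Outline}

Throughout this section, $A=C^*(M)$, $A'=C^*(N)$, and $f:A\to A'$ is an equivalence of $E_r$-algebras. Then $N$ has dimension $d$, and $\omega_Nf=\lambda\omega_M$ for a unit $\lambda\in k$. Using (\ref{Edual}), we define an equivariant equivalence
\[
\Phi_f=\lambda^{-1}HH(f)^*:\LC(N)\longrightarrow\LC(M).
\]

\begin{lem}\label{Lunit}
If $\Phi_f\tau_j(N)=\tau_j(M)$, then $\Phi_f$ is a $j$-equivalence.
\end{lem}

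\begin{proof}
The map $f$ induces an isomorphism of algebras $z\mapsto z'$ from $HH^*(A)$ to $HH^*(A')$, and $\iota_{z'}HH(f)=HH(f)\iota_z$. So
\[
\Phi_fD_N(z')=(\Phi_f\tau_0(N))\circ\iota_z=D_M(z).
\]
By Proposition \ref{Pcj}, $\Phi_f$ preserves the loop product.
\end{proof}

\begin{defi}
A \emph{natural trace of order $j$} for $E_r$-algebras is a map $t_B:HH(B)|_{\CP^j}\to B$ of local systems on $\CP^j$, natural in the $E_r$-algebra $B$, which is homotopic to $\eps$ whenever $B$ is commutative.
\end{defi}

\begin{lem}\label{Ltrace}
If there is a natural trace of order $j$ for $E_r$-algebras, then $\Phi_f$ is a $j$-equivalence.
\end{lem}

\begin{proof}
We have $\Phi_f\tau_j(N)=\lambda^{-1}\omega_Nt_{A'}HH(f)=\lambda^{-1}\omega_Nft_A=\tau_j(M)$, and Lemma \ref{Lunit} applies.
\end{proof}

We construct natural traces in subsections \ref{SSround} and \ref{SSodd}. In subsection \ref{SSE2} we treat $r=2$ by checking the hypothesis of Lemma \ref{Lunit} directly.

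\subsection{Families of round circles}\label{SSround}

\begin{prop}\label{Pround}
If $r\geq2j+3$, there is a natural trace of order $j$ for $E_r$-algebras.
\end{prop}

\begin{proof}
The rotation of $S^1\times\R^{r-1}$ defines a functor $B\T\to\Mfld_r$. Its restriction to $\CP^j$ classifies the bundle of framed manifolds $S^{2j+1}\times\R^{r-1}\to\CP^j$ given by the Hopf fibration. We shall construct a fiberwise framed embedding of this bundle into $\R^r$.

The inclusion $S^{2j+1}\subset\mathbb{C}^{j+1}\subset\R^r$ embeds each fiber as a unit circle, whose velocity at $z$ is $iz$. Since $2j+1<r-1$, the map $S^{2j+1}\to S^{r-1}$, $z\mapsto iz$, is homotopic to the constant map at the first basis vector $e_1$. Lifting the homotopy along the fibration $SO(r)\to S^{r-1}$, we obtain maps $g_s:S^{2j+1}\to SO(r)$ for $0\leq s\leq1$ with $g_0=1$ and $g_1(z)e_1=iz$.

Let $\rho$ be a diffeomorphism from $\R^{r-1}$ onto its open ball of radius $1/2$ which is the identity near $0$. The map
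\[
(z,v)\longmapsto z+g_1(z)(0,\rho(v))
\]
embeds each fiber as a tubular neighborhood of a unit circle. Its fiberwise derivative along $v=0$ is $g_1(z)$. As $\R^{r-1}$ is contractible, the maps $g_s$ give the required homotopy of framings.

By (F1) and (F2), this family induces a natural map $t_B:HH(B)|_{\CP^j}\to B$. If $B$ is commutative, then by (F3) $t_B$ depends only on the underlying family of maps of spaces. The target $\R^r$ is contractible, so $t_B\simeq\eps$.
\end{proof}

\subsection{Improvement in odd characteristic}\label{SSodd}

In this subsection, $k$ is a field of odd characteristic $p$. Recall that, for $r\geq2$, the cohomology of $E_r(q)$ is generated by classes of degree $r-1$, each pulled back from a pair of the $q$ cubes. We use the following theorem.

\begin{thm}[\cite{bh1,bh2}]\label{Tbh}
Let $r\geq3$ and $\zeta\in\F_p^\times$. The $p$-completion of $E_r$ has an automorphism, as an $\infty$-operad under $E_1$, which acts on $H_{w(r-1)}(E_r(q);\F_p)$ as multiplication by $\zeta^w$ for all $w$ and $q$.
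\end{thm}

\begin{prop}\label{Podd}
If $r\geq4$ and $2j\leq(p-1)(r-3)$, there is a natural trace of order $j$ for $E_r$-algebras over $k$.
\end{prop}

\begin{proof}
Let $\mathcal I$ be the $\infty$-category of finite disjoint unions of intervals $V$ with a morphism $V\to S^1$ in $\Mfld_1$. The map $E_1\to E_r$ makes $V\mapsto E_r(\pi_0V)$ a contravariant functor of the $1$-manifold $V$. Put
\[
X=\lim_{V\in\mathcal I^{op}}C_*(E_r(\pi_0V)).
\]
The group $\T$ acts on $X$ through its action on $\mathcal I$. The structure maps of an $E_r$-algebra $B$ and the colimit formula in (F1) give a natural equivariant pairing $X\otimes HH(B)\to B$.

The category $\mathcal I$ has an initial object, so the limit of the constant diagram $k$ is $k$. The augmentations therefore give an equivariant map $\pi:X\to k$. For commutative $B$, the pairing is $\eps\circ(\pi\otimes1)$. So it is enough to find a section of $\pi$ over $\CP^j$. Let $\tilde X$ be the fiber of $\pi$. The obstruction to a section is an element
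\[
o\in G=\pi_{-1}\big(\textstyle\lim_{\CP^j}\tilde X\big).
\]

Let $\zeta$ be a generator of $\F_p^\times$. The automorphism of Theorem \ref{Tbh} induces an equivariant automorphism $\sigma$ of $X$ over $k$, since $p$-completion does not change the chains of the simply connected spaces $E_r(q)$. By naturality, $\sigma o=o$. We shall show that $\sigma$ fixes no nonzero element of $G$.

The cyclic bar construction is indexed by a final functor $\Delta^{op}\to\mathcal I$ (see \cite[\S5.5.3]{lurie}). So $\tilde X$ is the totalization of $[q]\mapsto\tilde C_*(E_r(q+1))$. Here the cubes are numbered $0,\dots,q$, and the codegeneracies forget one of the cubes $1,\dots,q$. A product of $w$ generators of the cohomology involves at most $2w$ cubes. Hence the normalized part of $H_{w(r-1)}(E_r(q+1))$ vanishes for $q>2w$. It follows that the terms of weight $w\geq1$ in the spectral sequence of the totalization lie in total degrees at least $w(r-3)$. As $r\geq4$, each total degree contains finitely many terms, and the spectral sequence converges strongly. Consequently, for $n<(p-1)(r-3)$, the group $\pi_n\tilde X$ has a finite filtration on whose quotients $\sigma$ acts by scalars $\zeta^w$ with $1\leq w\leq p-2$. None of these scalars is $1$.

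The cells of $\CP^j$ give $G$ a finite $\sigma$-stable filtration whose quotients are subquotients of $\pi_{2i-1}\tilde X$ with $0\leq i\leq j$. Since $2j-1<(p-1)(r-3)$, the number $1$ is not an eigenvalue of $\sigma$ on $G$. Thus $o=0$.
\end{proof}

\subsection{The case $r=2$}\label{SSE2}

The annulus $S^1\times\R$ with its product framing admits no morphism to $\R^2$. We use instead the two framings which differ from it by one turn.

\begin{prop}\label{PE2}
Suppose that $2$ is invertible in $k$ and that $f$ is an equivalence of $E_2$-algebras. Then $\Phi_f$ is a $0$-equivalence.
\end{prop}

\begin{proof}
\textit{Step 1. Constructions in $\Mfld_2$.} Let $R$ be the plane with its standard framing. Juxtaposition in the first coordinate makes $R$ an associative algebra in $\Mfld_2$. Choose a smooth function $\beta$ with $\beta(s)=0$ for $s\leq0$ and $\beta(s)=1$ for $s\geq1$. Let $Q_\pm$ be the plane whose frame at $(s,y)$ is the standard one rotated by the angle $\pm2\pi\beta(s)$. The framing is standard at both ends, so $Q_\pm$ is an $R$-bimodule. Recall from \cite{af} that a gluing along collars gives a map from the corresponding two-sided bar construction to the glued manifold.

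The framing on the union of $Q_+$ and $Q_-$ along an end is homotopic to the standard one, relative to the outer ends. This gives a map of simplicial $R$-bimodules
\[
\mathrm{Bar}_\bullet(Q_+,R,Q_-)\longrightarrow R.
\]
Gluing the two ends of $Q_\pm$ to those of $R$ gives an annulus $(\R/\Z)\times\R$ whose framing makes $\pm1$ turn relative to the product framing. The two maps $(s,y)\mapsto\exp(\pm2\pi i(s+iy))$ are orientation-preserving embeddings in the plane, and their derivatives have winding numbers $\pm1$. So both annuli admit morphisms to $\R^2$, and we obtain maps
\[
\mathrm{Bar}_\bullet(Q_\pm,R\sqcup R^{op},R)\longrightarrow\R^2 .
\]
We fix these three maps.

\textit{Step 2. A natural bimodule map.} For an $E_2$-algebra $B$, Step 1 and (F1) give $B$-bimodules $P_\pm=\int_{Q_\pm}B$, a bimodule map $\mu:P_+\otimes_BP_-\to B$, and maps $t_\pm:P_\pm\otimes_{B^e}B\to B$. All are natural in $B$.

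Put $W=\Hom(B,k[-d])$. For a bimodule $P$, maps $P\otimes_{B^e}B\to k[-d]$ correspond by adjunction to bimodule maps $P\to W$. Given $\omega:B\to k[-d]$, let $\psi_\pm:P_\pm\to W$ correspond to $\omega t_\pm$. When $\mu$ is an equivalence, put
\[
\Psi(B,\omega)=(\psi_+\otimes_B\psi_-)\circ\mu^{-1}:B\longrightarrow W\otimes_BW .
\]
This bimodule map is natural for $E_2$-equivalences preserving $\omega$.

Suppose $B$ is commutative. The functor from $\Mfld_2$ to spaces sends $R$, $Q_\pm$ and $\R^2$ to the terminal object. So it sends the bimodule structures and the three maps of Step 1 to the unique ones with target a point. By (F3), there are equivalences of bimodules $P_\pm\simeq B$ under which $\mu$ is the canonical equivalence $B\otimes_BB\simeq B$ and both $t_+$ and $t_-$ are $\eps$. Hence
\begin{equation}\label{Esquare}
\Psi(B,\omega)=\psi\otimes_B\psi,
\end{equation}
where $\psi:B\to W$ corresponds to $\omega\eps$.

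\textit{Step 3. Taking the square root.} Take $B=A$. Let $\psi,\psi':A\to W$ correspond to $\tau_0(M)$ and $\Phi_f\tau_0(N)$ respectively. By Poincar\'e duality $\psi$ is an equivalence, so $\psi'=\psi v$ for a unique $v\in HH^0(A)$.

The map $f$ is an $E_2$-equivalence from $(A,\omega_M)$ to $(A',\lambda^{-1}\omega_N)$. Applying (\ref{Esquare}) to both pairs, we get $\psi'\otimes_A\psi'=\psi\otimes_A\psi$. Therefore
\[
v^2=v\otimes_Av=1 .
\]
Both $\psi$ and $\psi'$ send $1\in H^0(A)$ to $\omega_M$, so $v(1)=1$. The bimodule map $v+1$ thus acts on $H^*(A)$ as multiplication by $2$, and so it is an equivalence. From $(v+1)(v-1)=0$ we obtain $v=1$. This means $\Phi_f\tau_0(N)=\tau_0(M)$, and Lemma \ref{Lunit} completes the proof.
\end{proof}

\section{Manifolds distinguished by string topology}\label{Snoninv}

\subsection{Cochain algebras of sphere bundles}

Heuts and Land \cite{hl} showed that the cochain algebra of an $r$-fold suspension is trivial as an $E_r$-algebra. We need a fiberwise version, and we give a direct proof. In this subsection we allow $k=\Sph$.

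\begin{lem}\label{Lbundle}
Let $\xi$ be a $k$-orientable vector bundle of rank $l$ over a closed manifold $S$, and let $r\geq1$. The sphere bundle of $\xi\oplus\R^{r+1}$ and the product $S\times S^{l+r}$ have $E_r$-equivalent cochain algebras over $k$.
\end{lem}

\begin{proof}
The sphere bundle is a bundle of pointed spaces with fibers $S^{\xi_b}\wedge S^r$, $b\in S$. Let $J_b$ be the non-unital commutative algebra of reduced cochains on the fiber. The cochain algebra of the total space is $\lim_{b\in S}(k\oplus J_b)$. So it suffices to show that the local system $b\mapsto J_b$ of non-unital $E_r$-algebras is constant.

For $q\geq1$, let $\mathcal D(q)$ be the space of $q$-tuples of little $r$-cubes which are allowed to overlap. These contractible spaces form an operad $\mathcal D$. It contains the non-unital little cubes operad. It also contains the non-unital commutative operad, as the tuples of identity cubes, and this inclusion is an equivalence.

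A little cube $c$ has a collapse map $c^!:S^r\to S^r$. We let $\mathcal D$ coact on $S^{\xi_b}\wedge S^r$ by
\[
(c_1,\dots,c_q):\ y\wedge s\longmapsto(y\wedge c_1^!s)\wedge\dots\wedge(y\wedge c_q^!s).
\]
This is continuous in $b$. On the commutative operad it is the diagonal. So its restriction to the little cubes operad induces the underlying $E_r$-structure of $J_b$.

If $q\geq2$ and the cubes have disjoint interiors, the displayed map is constant at the basepoint. The coaction of the little cubes operad therefore factors through its quotient, in pointed spaces, by all arities $q\geq2$. This quotient is equivalent to the identity operad. Thus $b\mapsto J_b$ is obtained from its underlying local system of $k$-modules by giving each module the zero multiplication. That local system is constant because $\xi$ is $k$-orientable.
\end{proof}

\begin{rem}
The last assertion of Theorem \ref{main3} has no integral analogue. Indeed, $TS^{11}=\xi\oplus\R^3$ with $\xi$ stably trivial. By Lemma \ref{Lbundle} and Theorem \ref{main3}, the unit tangent bundle of $S^{11}$ and $S^{11}\times S^{10}$ have equivalent Cohen-Jones ring spectra. They are not homotopy equivalent, by \cite{jw} and \cite{adams}.
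\end{rem}

\begin{defi}
Let $p$ be a prime and $r\geq1$. Let $\eta$ be the canonical complex line bundle over $\CP^{p-1}$. We denote by $M_{p,r}$ the sphere bundle of $\eta\oplus\R^{r+1}$, and we put
\[
N_{p,r}=\CP^{p-1}\times S^{r+2},\qquad j(p,r)=\Big\lfloor\frac{(p-1)(r-1)}{2}\Big\rfloor .
\]
\end{defi}

Both manifolds are simply connected and have dimension $d=2p+r$. By Lemma \ref{Lbundle}, their cochain algebras are $E_r$-equivalent over $\Z$, and hence over every ring.

\subsection{Equivariant classes of constant loops}

We fix $p$ and $r$, and we put $m=r+2\geq3$ and $j=j(p,r)$. In this subsection the coefficients are $\F_p$ unless stated otherwise.

\begin{prop}\label{Pzero}
\begin{itemize}
\item[(1)] $\kappa_j(N_{p,r})=0$.
\item[(2)] With any coefficients, $[N_{p,r}]$ lies in the image of $\Delta$.
\end{itemize}
\end{prop}

\begin{proof}
Consider the equivariant map $\CP^{p-1}\times LS^m\to LN_{p,r}$ given by constant loops in the first factor. It sends $[\CP^{p-1}]\times\kappa_j(S^m)$ to $\kappa_j(N_{p,r})$, and it commutes with $\Delta$. So it is enough to prove both claims for $S^m$.

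(1) We apply (\ref{Ecc}) to $Y=S^{m-1}$. Below degree $p(m-1)$, only the summands with $i<p$ contribute. Such a summand is concentrated in degree $i(m-1)$. It vanishes unless the cyclic permutation of $(S^{m-1})^{\wedge i}$ has degree $1$, that is, unless $(i-1)(m-1)$ is even. So below degree $p(m-1)$, the homology $H_*^{\T}(LS^m,*)$ is concentrated in degrees congruent to $m-1$ modulo $2$.

The class $\kappa_j(S^m)$ maps to zero in $H_*(B\T)$, so it lies in the summand $H_*^{\T}(LS^m,*)$. Its degree $m+2j$ is congruent to $m$ modulo $2$, and
\[
m+2j\leq m+(p-1)(m-3)=p(m-1)-(2p-3)<p(m-1).
\]
Hence it is zero.

(2) Let $a\in H_{m-1}(LS^m;\Z)$ be represented by the adjoint of a map $S^1\times S^{m-1}\to S^m$ of degree one. The evaluation $LS^m\to S^m$ sends $\Delta a$ to $\pm[S^m]$. Since $m\geq3$, we have $H_m(\Omega S^m;\Z)=0$, so the evaluation is injective on $H_m$ by the Wang sequence. Thus $\pm\Delta a$ is the class of constant loops.
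\end{proof}

\begin{prop}\label{Pnonzero}
$\kappa_j(M_{p,r})\neq0$.
\end{prop}

\begin{proof}
Collapsing a section gives a map from $M_{p,r}$ to the Thom space $T=\Sigma^r\CP^p$ of $\eta\oplus\R^r$. It sends the fundamental class to a generator $[T]$ of $H_d(T)$. Let $x\in H^m(T)$ be the Thom class. It is the suspension of a generator of $H^2(\CP^p)$, so $P^1x$ generates $H^d(T)$.

Restriction to constant loops, followed by evaluation on $[T]$, defines an $\F_p[u]$-linear map
\[
\theta:H^*_{\T}(LT,*)\longrightarrow\tilde H^*(T)\otimes\F_p[u]\longrightarrow\F_p[u]
\]
which lowers degree by $d$. It suffices to find a class $w$ of degree $d+2j$ with $\theta(w)\neq0$. Indeed, the pullback of $w$ then pairs nontrivially with $\kappa_j(M_{p,r})$.

\textit{Step 1. A class of higher degree.} Evaluation at the $p$-th roots of unity is a $C_p$-equivariant map $LT\to T^{\wedge p}$. Let $\phi\in H^{pm}_{C_p}(LT,*)$ be the pullback of the external power $x^{\otimes p}$. On constant loops this map is the diagonal. By the definition of the reduced powers \cite[Chapter VII]{se}, the component of the restriction of $\phi$ in $H^d(T)\otimes H^{pm-d}(BC_p)$ is the product of $P^1x$ and a generator. In particular it is nonzero.

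Let $t$ generate $H^1(BC_p)$. The Borel construction for $C_p$ is a bundle over that for $\T$ with fiber the circle $\T/C_p$, and $t$ restricts to a generator on the fiber. By the Leray-Hirsch theorem, $\phi=\phi_0+t\phi_1$ with $\phi_0,\phi_1\in H^*_{\T}(LT,*)$. By the previous paragraph, $\theta(\phi_0)+t\theta(\phi_1)\neq0$. So there is a class $\phi'\in H^*_{\T}(LT,*)$ of degree $pm$ or $pm-1$ with $\theta(\phi')\neq0$.

\textit{Step 2. Division by $u$.} The map $\theta$ factors through the quotient $Q$ of $H^*_{\T}(LT,*)$ by its $u$-power torsion. We compute $Q$ in degrees at most $pm$ from (\ref{Ecc}), with $Y=\Sigma^{r-1}\CP^p$. The reduced cohomology of $Y$ has a basis $y_1,\dots,y_p$ in degrees $m-1,m+1,\dots$. There are three kinds of summands.
\begin{itemize}
\item If $p$ does not divide $i$, then $u$ acts as zero on the $i$-th summand.
\item If $i\geq2p$, the $i$-th summand begins in degree $i(m-1)\geq2p(m-1)>pm$.
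\item The $p$-th summand is $H^*(C_p;\tilde H^*(Y)^{\otimes p})$. The free orbits of the basis of $\tilde H^*(Y)^{\otimes p}$ contribute classes killed by $u$. Each $y_i^{\otimes p}$ contributes a shifted copy of $H^*(BC_p)$, which for $i\geq2$ begins in degree at least $p(m+1)$.
\end{itemize}
So in degrees at most $pm$, we have $Q=H^*(BC_p)\cdot y_1^{\otimes p}$. This $\F_p[u]$-module is generated in degrees $p(m-1)$ and $p(m-1)+1$. Hence $\phi'=u^bw$ in $Q$, for some $b\geq0$ and some class $w$ in one of these two degrees. Then $\theta(w)\neq0$, and so $\deg w-d$ is even. Since
\[
p(m-1)-d=(p-1)(r-1)-1,
\]
the number $\deg w-d$ is the even one of $(p-1)(r-1)-1$ and $(p-1)(r-1)$. This is $2j$.
\end{proof}

\begin{rem}
For $r=1$ one can see directly that $[M_{p,1}]$ is not in the image of $\Delta$. The dual $\Delta^*$ is a derivation of $H^*(LM_{p,1})$ which squares to zero and commutes with $P^1$. Regard the Thom class $x$ as a class on $LM_{p,1}$. As $\Delta^*x$ has degree two, $\Delta^*P^1x=(\Delta^*x)^p$. So
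\[
P^1x-x(\Delta^*x)^{p-1}
\]
is killed by $\Delta^*$. On constant loops it restricts to $P^1x$, which is nonzero on the fundamental class.
\end{rem}

\subsection{Proof of Theorems \ref{main1} and \ref{main2}}

\begin{proof}[Proof of Theorem \ref{main2}]
(1) In characteristic zero, $E_1$-equivalent cochain algebras are equivalent as commutative algebras by the theorem of \cite{cprw} quoted above. A commutative equivalence $f$ commutes with the equivariant map $\eps$. So $\Phi_f$ is an $\infty$-equivalence by Lemma \ref{Lunit}.

For the upper bounds in (2) and (3), we use Lemma \ref{Ltrace}. Proposition \ref{Pround} gives $r_j(k)\leq2j+3$ for every $k$. Suppose that the characteristic $p$ is odd. Proposition \ref{PE2} gives $r_0(k)\leq2$. For $j\geq1$, Proposition \ref{Podd} applies to $r=\lceil2j/(p-1)\rceil+3$.

For the lower bounds, let $p$ be the characteristic of $k$, or let $p=2$ if $k=\Z$. Extension of fields does not affect whether a homology class vanishes. By Lemma \ref{Lkappa} (2) and Propositions \ref{Pzero} and \ref{Pnonzero}, the manifolds $M_{p,r}$ and $N_{p,r}$ are not $j$-equivalent over $k$ when $j\geq j(p,r)$. Their cochain algebras are $E_r$-equivalent, so $r_j(k)>r$ for such $j$. For $p=2$ we take $r=2j+2$. For odd $p$ we take $r=\lfloor2j/(p-1)\rfloor+1$. This gives the stated bounds. Finally, $r_\infty(k)\geq r_j(k)$ for all $j$, so $r_\infty(k)=\infty$ in cases (2) and (3).
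\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
The invariance follows from Lemma \ref{Lkappa} (1) and the case $j=0$ of Theorem \ref{main2}.

For the sharpness, note that $j(p,1)=0$ for every prime $p$ and that $j(2,2)=0$. Let $(p,r)$ be one of these pairs, and let $k$ have characteristic $p$. The unit of $\LH_*(N_{p,r};k)$ lies in the image of $\Delta$ by Proposition \ref{Pzero} (2). The unit of $\LH_*(M_{p,r};k)$ does not, by Proposition \ref{Pnonzero} and Lemma \ref{Lkappa} (3). So these BV-algebras are not isomorphic, although the integral cochain algebras are $E_r$-equivalent. The pairs $(M_{p,1},N_{p,1})$ are the examples in (1), and $(M_{2,2},N_{2,2})$ is the example in (2).
\end{proof}

\end{document}
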